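# Reed–Muller codes achieve capacity uniformly over symmetric channels

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Bits are written as $\pm1$, so a binary linear code is a subgroup of $\{\pm1\}^n$. Let $X$ be a uniform codeword and $Y$ its output through a binary memoryless symmetric (BMS) channel $W$ of capacity $C(W)$. Let $P_B(W)$ be the maximum-likelihood block error probability.

For a transitive code, $e(W)$ is the least error probability for guessing $X_x$ from the other outputs $Y_{\sim x}$. It bounds the usual bit error, and $P_B\le n\,e(W)$.

The Gaussian channel $\mathsf G_t$ outputs $Y^t=\sqrt t\,X+w$, with $w$ standard Gaussian. The code $RM(m,r)$ has length $n=2^m$, dimension $k=\binom m{\le r}$ and rate $R=R(m,r)=k/n$. Logarithms are to base 2.

### Best previous results

* **Fixed channel.** Abbe and Sandon [AS] proved $P_B\le 2^{-2^{\Omega(\sqrt m)}}$ when $W$ is fixed and $\limsup R<C(W)$. This followed the erasure case [KKM+] and the bit-error theorem of Reeves and Pfister [RP].
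* **Vanishing rate.** Here achieving capacity means decoding whenever $R\le(1-\delta)C(W)$, with $W$ depending on $m$. Abbe, Shpilka and Wigderson [ASW] proved this for $r=o(m)$ on the erasure channel (BEC) and the binary symmetric channel (BSC). Sberlo and Shpilka [SS] reached $r\le m/50$ on the BEC and $r\le m/70$ on the BSC. To my knowledge, $r=\gamma m$ with $1/50<\gamma<1/2$ was open even for erasures.
* **Gap to capacity.** Put $\Delta=C(W)-R$. The proofs in [AS] and in Pfister–Reeves [PR] combine a bit error of $2^{-\Omega(\Delta\sqrt m\log m)}$ with a list-decoding step that needs bit error $2^{-\omega(\sqrt m)}$. They give no block-error bound for $\Delta\le1/\log m$.
* **Doubly transitive codes.** These achieve capacity in bit error on the BEC [KKM+]. On other channels, capacity was known only under an additional nesting hypothesis [RP, PR].

### New results

The main theorem removes the fixed-channel hypothesis from the capacity theorem of [AS].

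**Theorem 1.** Fix $\delta>0$ and let $m\to\infty$. Let the degree $r\ge1$ and the BMS channel $W$ depend arbitrarily on $m$. If $R(m,r)\le(1-\delta)C(W)$, then $RM(m,r)$ has $P_B(W)\to0$.

By Fano's inequality, $R\le(1+o(1))C(W)$ is necessary. So Theorem 1 settles the low-rate capacity problem for every degree and every BMS channel.

**Theorem 2.** Let $W$ be a BMS channel of capacity $C$, let $0\le j\le m-r$, and suppose $R'=R(m-j,r)<C$. Put $\delta=(C-R')/\min\{C,1-R'\}$. Then $RM(m,r)$ satisfies
$$e(W)\le\exp(-\delta^2\,2^{j-1}).$$

**Corollary 3.**

(a) If $m\ge2$ and $\Delta=C(W)-R>0$, then
$$P_B\le 2^m\exp\big(-\Delta^2\,2^{\Delta\sqrt{m/2}}/16\big).$$
In particular, $P_B\to0$ whenever $\Delta\ge 3\log m/\sqrt m$.

(b) Fix $\gamma<1<\zeta$. If $R\le1-\varepsilon$, $n^{-\gamma}\le\varepsilon\le1/2$ and $1-C(W)\le\varepsilon^\zeta$, then $P_B\to0$.

For constant $\Delta$, part (a) recovers the bound of [AS]. At constant rate, consecutive Reed–Muller rates differ by $\Theta(1/\sqrt m)$, so (a) locates the largest decodable degree to within $O(\log m)$. For the BEC, part (b) proves the Weak Random Erasure Recovery conjecture of Błasiok, Lou, Rosen and Sudan [BLRS].

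**Theorem 4.** Fix $t>0$. Every sequence of doubly transitive binary linear codes with $n\to\infty$ and $\limsup R<C(\mathsf G_t)$ has $e(\mathsf G_t)\to0$.

This covers extended primitive narrow-sense BCH codes and extended quadratic-residue codes.

Theorems 1 and 4 rest on the following result, which assumes no symmetry. It is an analogue for Gaussian decoding of the Friedgut–Bourgain booster theorems for monotone properties [Fr].

**Theorem 5.** For all $\delta,\varepsilon>0$ and $\lambda>1$ there is an $M$ with the following property. Let $\mathcal C$ be any binary linear code, $o$ any coordinate, and $t>0$. Suppose $X_o$ can be guessed from $Y^t_{\sim o}$ with error at most $(1-\delta)/2$. Then some set $A\not\ni o$ of at most $M$ coordinates satisfies
$$\operatorname{mmse}(X_o\mid Y^{\lambda t},X_A)\le\varepsilon .$$

Here mmse is the expected conditional variance. The independence of $M$ from $t$ is what handles vanishing rates.

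**Limits.** The proof gives no explicit $M$. Theorem 4 concerns only bit error on the Gaussian channel. For $R\to1$, Corollary 3(b) does not reach the sharp condition $1-C\le(1-\delta)(1-R)$.

## 2. Three information inequalities

The first lemma is a form of the EXIT area argument used in [KKM+, RP, AS].

**Lemma 6.** Consider a transitive linear code of rate $0<R<1$.

(a) If a BMS channel $W'$ is degraded from $W$, with outputs $Y'$ and $Y$, then
$$2n\,e(W)\,\big(C(W)-C(W')\big)\le I(X;Y)-I(X;Y').$$

(b) If $R<C=C(W)$, then $1-2e(W)\ge (C-R)/\min\{C,1-R\}$.

*Proof.* (a) For one channel use with input $B$ and $\Pr(B=1)=p$, let $J(p)=I(B;Y\mid Y')$. If $S$ is side information on $B$, then
$$I(B;Y\mid Y')=I(B,S;Y\mid Y')\ge I(B;Y\mid Y',S).$$
So $J$ is concave. Since $J(0)=J(1)=0$, we get $J(p)\ge2\min(p,1-p)\,(C(W)-C(W'))$. The same side-information inequality gives
$$I(X;Y\mid Y')=\sum_x I(X_x;Y_x\mid Y',Y_{<x})\ge\sum_x I(X_x;Y_x\mid Y'_x,Y_{\sim x}).$$
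Each term on the right is $\mathbb E\,J(\Pr(X_x=1\mid Y_{\sim x}))$, which proves (a).

(b) Taking $W'$ useless in (a) gives $2e(W)\le R/C$. Next,
$$n(C-R)\le nC-I(X;Y)=\sum_x I(Y_x;Y_{<x}).$$
At $nR$ positions, $X_x$ is independent of $X_{<x}$ and the term vanishes. Every other term is at most $I(X_x;Y_{\sim x})\le1-2e(W)$. ∎

**Lemma 7.** Consider a transitive linear code and $t<t'$. Let $T$ be a random list of coordinates, independent of the transmission. If $\frac1n\sum_x\operatorname{mmse}(X_x\mid Y^t,T,X_T)\le\eta$, then
$$2e(\mathsf G_{t'})\big(C(\mathsf G_{t'})-C(\mathsf G_t)\big)\le \mathbb E|T|/n+\eta\,(t'-t).$$

*Proof.* Realize $Y^t$ as a degradation of $Y^{t'}$. Then
$$I(X;Y^{t'}\mid Y^t)\le\mathbb E|T|+I(X;Y^{t'}\mid Y^t,T,X_T).$$
For any prior, the I-MMSE formula [GSV] states that $\frac{d}{dt}I(X;Y^t)=\frac1{2\ln2}\sum_x\operatorname{mmse}(X_x\mid Y^t)$. Since mmse decreases in $t$, the last term above is at most $n\eta(t'-t)$. Apply Lemma 6(a). ∎

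Every BMS channel is a mixture of BSCs with crossover probability $(1-\theta)/2$, where $\theta\in[0,1]$ is known to the receiver. Its capacity is
$$C(W)=\mathbb E\sum_{i\ge1}c_i\theta^{2i},\qquad c_i=\frac1{2i(2i-1)\ln2},\qquad \sum_i c_i=1 .$$
Hence its Bhattacharyya parameter satisfies
$$\mathbb E\sqrt{1-\theta^2}\le1-\mathbb E\theta^2/2\le e^{-C(W)/2}.\tag{1}$$

**Lemma 8.** Fix $\lambda>1$. Let $W_0$ be a Gaussian channel or a BSC whose capacity is small enough in terms of $\lambda$. Let $W_1$ be a BMS channel with $C(W_1)\ge\lambda C(W_0)$. Then, for every code, $I(X;Y)$ is at least as large on $W_1$ as on $W_0$.

*Proof.* For one input bit of mean $\mu$, a BMS channel $W$ has mutual information
$$I_W(\mu)=\mathbb E\sum_i c_i\theta^{2i}(1-\mu^{2i})\ge(1-\mu^2)C(W).$$
As $C(W_0)\to0$, we also have $I_{W_0}(\mu)\le(1+o(1))(1-\mu^2)C(W_0)$, uniformly in $\mu$. For the BSC, use $1-\mu^{2i}\le i(1-\mu^2)$. For $\mathsf G_t$, use $I\le\frac12\log(1+t(1-\mu^2))$ and $C(\mathsf G_t)\sim t/(2\ln2)$.

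Thus $I_{W_1}\ge I_{W_0}$ pointwise. Replace the channel one coordinate at a time, using $I(X;Y)=I(X;Y_{\sim x})+I(X_x;Y_x\mid Y_{\sim x})$. ∎

## 3. Proofs of Theorem 2 and Corollary 3

Voting over subspaces is the decoding idea of [AS, AS2]. We analyze the vote with Finner's inequality, as in the read-$k$ Chernoff bound of [GLSS].

**Finner's inequality [Fi].** Let $(Y_x)$ be independent, and let each $F_V\ge0$ depend only on the variables indexed by $V$. If $w_V\ge0$ and $\sum_{V\ni x}w_V\le1$ for all $x$, then $\mathbb E\prod_V F_V^{w_V}\le\prod_V(\mathbb EF_V)^{w_V}$.

*Proof of Theorem 2.* Let $V$ range over the linear subspaces of $\mathbb F_2^m$ of dimension $m-j$. The code restricted to $V$ is $RM(m-j,r)$. Put
$$\hat X_V=\operatorname{sign}\mathbb E[X_0\mid Y_{V\setminus0}],\qquad\operatorname{sign}0=0.$$
Condition on $X$, so that the $Y_x$ are independent. By symmetry and Lemma 6(b), $X_0\hat X_V\in[-1,1]$ has mean at least $\delta$. By Hoeffding's lemma, $F_V=\exp(-\delta X_0\hat X_V)$ has mean at most $e^{-\delta^2/2}$.

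Give all the $V$ equal weights $w_V$, with total $2^j$. A nonzero point lies in a fraction $(2^{m-j}-1)/(2^m-1)\le2^{-j}$ of them. So Finner's inequality applies to $(Y_x)_{x\neq0}$, and
$$\Pr\Big(\sum_V X_0\hat X_V\le0\Big)\le\mathbb E\prod_VF_V^{w_V}\le e^{-\delta^22^{j-1}}.\qquad∎$$

We need two facts about $R(N,r)=\Pr(\mathrm{Bin}(N,\frac12)\le r)$. The first is
$$R(N-1,r)-R(N,r)=2^{-N}\binom{N-1}r\le\frac1{2\sqrt N}.\tag2$$
For the second, suppose $|r-m/2|\le bm$, where $m^{-1/2}\le b=o(1)$, and suppose $jb=o(1)$. Then
$$R(m-j,r)\sim R(m,r),\qquad 1-R(m-j,r)\sim1-R(m,r).\tag3$$
Indeed, let $m-j\le N\le m$. For $|i-r|\le1/b$, consecutive coefficients $\binom Ni$ have ratio $1+O(b)$. So $2^{-N}\binom Nr=O(b)\min\{R(N,r),1-R(N,r)\}$, and the identity in (2) gives (3).

*Proof of Corollary 3.* (a) Take $j=\lfloor\Delta\sqrt{m/2}\rfloor\le m/2$. By (2), $R'\le R+j/\sqrt{2m}\le C-\Delta/2$. In particular $r<m-j$. Apply Theorem 2, with $\delta\ge\Delta/2$, and a union bound.

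(b) Put $\tau(N)=1-R(N,r)$ and $j=\lceil2\log m\rceil$. By Theorem 2 and a union bound, it suffices to show $\limsup\varepsilon^\zeta/\tau(m-j)<1$.

If $r\le m/2+m^{3/4}$, then $\tau(m-j)\sim\tau(m)\ge\varepsilon$. This follows from (2) when $r\le m/2$, and from (3) otherwise. It suffices because $\varepsilon^\zeta\le2^{1-\zeta}\varepsilon$.

If $r>m/2+m^{3/4}$, then $\varepsilon\le\tau(m)\le e^{-2\sqrt m}$. Also $\tau(m)\ge n^{-\gamma}$ forces $r\le(1-c)m$ for some $c=c(\gamma)>0$. The identity in (2) gives $\tau(N-1)\ge(1-\frac{r+1}N)\tau(N)$. Hence $\tau(m-j)\ge m^{-O(1)}\varepsilon$, and $\varepsilon^\zeta/\tau(m-j)\to0$. ∎

## 4. Proof of Theorem 5

We write a smoothed decoder as a function of countably many asymptotically Gaussian statistics of the noise. After a few coordinates are revealed, a Poincaré inequality shows that the relevant statistics take the same values on the true noise and on a posterior sample of it. This determines the target bit.

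Suppose the theorem fails for some $\delta,\varepsilon,\lambda$. For each $\nu\in\mathbb N$, choose $(\mathcal C,o,t)$ satisfying the hypothesis such that every $A\not\ni o$ with $|A|\le\nu$ has mmse greater than $\varepsilon$. We suppress the index $\nu$, and $\lim$ is taken along a fixed nonprincipal ultrafilter.

Put $s=\sqrt{\lambda t}$ and $y=s\mathbf1+w$, with $w$ standard Gaussian. Norms and Wiener chaoses refer to the law of $y$. Write $u_l$ for the $l$-th chaos component of $u$, and set
$$\|u\|_{H^1}^2=\mathbb Eu^2+\mathbb E|\nabla u|^2=\sum_l(1+l)\|u_l\|_2^2 .$$
We use these standard facts [NP, Chapter 2]:

* The $d$-th chaos consists of the $I_d(a)$, with $a$ a symmetric $d$-tensor, and $\|I_d(a)\|_2^2=d!\,|a|^2$.
* On polynomials of bounded degree, the $L^p$ norms with $2\le p<\infty$ are equivalent, uniformly in the dimension.
* The product formula is $I_d(a)I_l(b)=\sum_j j!\binom dj\binom lj I_{d+l-2j}(a\tilde\otimes_jb)$. Here $\tilde\otimes_j$ contracts $j$ indices and symmetrizes.

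### Step 1. A smooth decoder

Let $f(y)=\operatorname{sign}\sum_{x\in\mathcal C}x_o\exp\big(\sqrt t\sum_{i\ne o}x_iy_i\big)$ be the optimal guess at signal-to-noise ratio $t$. Put $\rho=\lambda^{-1/2}$ and
$$g(y)=\mathbb E_{w'}f\big(\rho y+\sqrt{1-\rho^2}\,w'\big),$$
with $w'$ standard Gaussian. Then $g$ is smooth and does not depend on $y_o$. It is *equivariant*: $g(cy)=c_og(y)$ for $c\in\mathcal C$, with products taken coordinatewise.

As a function of $w$, $g$ is the Ornstein–Uhlenbeck smoothing of $f(\sqrt t\mathbf1+w)$. Therefore
$$\mathbb Eg\ge\delta,\qquad\|g_l\|_2\le\rho^l.\tag4$$

### Step 2. Gaussian coordinates for $g$

This step is a limiting form of the decompositions of De–Servedio [DS] and Herry–Malicet–Poly [HMP]. We prove what we need.

Let $\mathcal P_d$ be the ultraproduct of the $d$-th chaoses. This is the Hilbert space of $L^2$-bounded sequences, modulo those with $\lim\|u\|_2=0$. The algebraic direct sum $\mathcal P=\bigoplus_d\mathcal P_d$ is an algebra, and multiplication is continuous on each $\mathcal P_d\times\mathcal P_l$. For $u\in\mathcal P_d$ and $v\in\mathcal P_l$, let $u\diamond v$ be the $\mathcal P_{d+l}$ component of $uv$.

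For $d\ge1$, call $Q=I_d(a)\in\mathcal P_d$ *primitive* if it is orthogonal to $\mathcal P_j\diamond\mathcal P_{d-j}$ for all $0<j<d$. Let $\|a\|_{j,d-j}$ be the operator norm of $a$ viewed as a matrix with $j$ row indices. Testing against its top singular vectors shows that
$$\lim\|a\|_{j,d-j}=0\qquad(0<j<d).\tag5$$

Define $\partial_Qu=\langle a,\nabla^du\rangle$. This operator is bounded on each $\mathcal P_l$. For primitive $Q$ and $Q'$, the following identities hold in $\mathcal P$.

1. $Qu=Q\diamond u+\partial_Qu$ for $u\in\mathcal P_l$. In the product formula, the terms $0<j<d$ vanish by (5), and the term $j=d$ is $\partial_Qu$.
2. $\partial_Q(uv)=u\,\partial_Qv+v\,\partial_Qu$. Up to constants, the other Leibniz terms are bounded by $\|a\|_{j,d-j}|\nabla^ju|\,|\nabla^{d-j}v|$.
3. $\partial_QQ'=\langle Q,Q'\rangle$. This is immediate if $\deg Q'\le d$. Otherwise both sides vanish, by (5) for $Q'$.

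Choose an orthonormal basis of the primitive elements in each degree. Call the union $(Q_i)$, with degrees $d_i$. By identities 2 and 3, $\partial_{Q_i}p(Q)=(\partial_ip)(Q)$ for every polynomial $p$. Gaussian integration by parts then gives
$$\lim\mathbb E[Q_i\,p(Q)]=\lim\mathbb E[(\partial_ip)(Q)].$$
So the limiting moments of the $Q_i$ are those of independent standard Gaussians.

Let $h_\alpha$ be the normalized Hermite polynomials, and put $\kappa(\alpha)=\sum_id_i\alpha_i$. By identity 1 and the Hermite recursion, $h_\alpha(Q)$ is proportional to the $\diamond$-product of the $Q_i$ with multiplicities $\alpha_i$. By induction on $l$ and the definition of primitive elements, such products span a dense subspace of $\mathcal P_l$. Hence $\{h_\alpha(Q):\kappa(\alpha)=l\}$ is an orthonormal basis of $\mathcal P_l$.

The number operator $L$ satisfies $2\langle\nabla u,\nabla v\rangle=uLv+vLu-L(uv)$. Since $Q_iQ_j-\mathbf 1_{i=j}\in\mathcal P_{d_i+d_j}$, we obtain
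$$\langle\nabla Q_i,\nabla Q_j\rangle=d_i\,\mathbf 1_{i=j}\quad\text{in }\mathcal P.\tag6$$

Expand $g_l=\sum_{\kappa(\alpha)=l}\phi_\alpha h_\alpha(Q)$ for every $l$. Only countably many $Q_i$ occur. Keep only these, and fix representing sequences for them. Let $\phi=\sum_\alpha\phi_\alpha h_\alpha$, a function of a standard Gaussian sequence. By (4),
$$\mathbb E\phi\ge\delta,\qquad\sum_{\kappa(\alpha)=l}\phi_\alpha^2\le\rho^{2l}.\tag7$$

Let $\ell^2_*$ be the sequence space with norm $|h|_*^2=\sum_i d_ih_i^2$, and put $\|\psi\|_*^2=\mathbb E\psi^2+\mathbb E|\nabla\psi|_*^2$. The $h_\alpha$ are orthogonal for this norm, with $\|h_\alpha\|_*^2=1+\kappa(\alpha)$. For a multi-index $\beta$, write $\partial_Q^\beta=\prod_i\partial_{Q_i}^{\beta_i}$. Then, for every polynomial $p$,
$$\lim\|\partial_Q^\beta g-p(Q)\|_{H^1}=\|\partial^\beta\phi-p\|_*.\tag8$$
This holds chaos by chaos, and (4) controls the tails uniformly in $\nu$.

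### Step 3. Choosing $A$

We use Maurey's sampling argument. Fix $\beta$. Then $u=\partial_Q^\beta g$ has the form $\sum_Ia_I\partial_Ig$, where $I$ ranges over coordinate tuples of a fixed length $d$, and $|a|$ is bounded in $\nu$. We may assume that no tuple with $a_I\neq0$ contains $o$, and that $a\ne0$.

Sample $I_1,\dots,I_N$ independently with probabilities $a_I^2/|a|^2$, and set
$$\tilde u=\frac{|a|^2}N\sum_{q=1}^N\frac{\partial_{I_q}g}{a_{I_q}}.$$
This estimator of $u$ is unbiased, so
$$\mathbb E\|\tilde u-u\|_{H^1}^2\le\frac{|a|^2}N\sum_I\|\partial_Ig\|_{H^1}^2\le\frac{|a|^2}N\sum_l(1+l)^{d+1}\rho^{2l}=O_\beta(1/N).$$
Fix a sample meeting this bound. The function $\tilde u$ is exactly equivariant under every $c\in\mathcal C$ that equals $1$ on the at most $dN$ sampled coordinates.

There are countably many $\beta$. Let both $N$ and the number of treated $\beta$ tend to infinity slowly with $\nu$. We obtain sets $A\not\ni o$ with $|A|\le\nu$ such that, writing $\mathcal C_A=\{c\in\mathcal C:c_A=\mathbf1\}$,
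$$\text{each }\partial_Q^\beta g\text{ is within }o(1)\text{ in }H^1\text{ of a }\mathcal C_A\text{-equivariant function.}\tag9$$

### Step 4. A Poincaré inequality for posterior pairs

Given $y$, draw $c\in\mathcal C_A$ with probability $e^{s\langle c,y\rangle}/\Lambda(y)$, where $\Lambda(y)=\sum_{x\in\mathcal C_A}e^{s\langle x,y\rangle}$. This is a posterior sample when $\mathbf1$ is sent and $X_A$ is revealed. By symmetry,
$$\Pr(c_o=-1)=\tfrac12\operatorname{mmse}(X_o\mid Y^{\lambda t},X_A)>\varepsilon/2.\tag{10}$$

Given $c$, the density of $y$ is proportional to
$$\exp\big(-|y|^2/2+s\langle\mathbf1+c,y\rangle-\ln\Lambda(y)\big).$$
This density is invariant under $y\mapsto cy$. Hence $y'=cy$ has the same law as $y$, and $u(y)-u(cy)$ has conditional mean zero for every polynomial $u$.

Since $\ln\Lambda$ is convex, the negative log-density has Hessian at least the identity. The Brascamp–Lieb inequality [BL] therefore gives $\operatorname{Var}F\le\mathbb E|\nabla F|^2$ under this density. Apply it to $F(y)=u(y)-u(cy)$ and average over $c$:
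$$\mathbb E\big(u(y)-u(y')\big)^2\le\mathbb E\,\big|\nabla u(y)-c\,(\nabla u)(y')\big|^2.\tag{11}$$

### Step 5. Passing to the limit

Put $\xi_i=\nabla Q_i(y)-c\,\nabla Q_i(y')$, and consider the countable family
$$\big(c_o,\ (Q_i(y))_i,\ (Q_i(y'))_i,\ (\langle\xi_i,\xi_j\rangle)_{i,j}\big).$$
Each member has all moments bounded in $\nu$. So along the ultrafilter the family converges in law, and in all mixed moments, to some $(\sigma,Z,Z',\Xi)$. Each of $Z$ and $Z'$ is a standard Gaussian sequence. By (10), $\Pr(\sigma=-1)\ge\varepsilon/2$.

Write $\Xi[h]=\sum_{i,j}\Xi_{ij}h_ih_j$. By (6), almost surely $0\le\Xi[h]\le4|h|_*^2$ for all finitely supported $h$. So $\Xi$ extends to a bounded positive semidefinite form on $\ell^2_*$. Applying (11) to $\sum_ih_iQ_i$, and then using continuity, gives
$$\mathbb E\langle h,Z-Z'\rangle^2\le\mathbb E\,\Xi[h]\qquad\text{for every deterministic }h\in\ell^2_*.\tag{12}$$

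We claim that for every $\psi=\partial^\beta\phi$, almost surely
$$\psi(Z')=\sigma\,\psi(Z)\qquad\text{and}\qquad\Xi[\nabla\psi(Z)]=0.\tag{13}$$

Let $p$ be a polynomial with $\|\psi-p\|_*\le\eta$, and put $v=p(Q)$. An equivariant $\tilde u$ satisfies $\tilde u(y')=c_o\tilde u(y)$ and $c\,\nabla\tilde u(y')=c_o\nabla\tilde u(y)$. So (8) and (9) give
$$\lim\|v(y')-c_ov(y)\|_2\le2\eta,\qquad\lim\|c_o\nabla v(y)-c\,\nabla v(y')\|_2\le2\eta.$$
Letting $\eta\to0$ in the first bound proves the first identity in (13), for every $\beta$. In particular, $\nabla\psi(Z')=\sigma\nabla\psi(Z)$.

Next, the chain rule gives the exact identity
$$c_o\sum_i\partial_ip(Q(y))\,\xi_i=\big[c_o\nabla v(y)-c\,\nabla v(y')\big]+c\sum_i\big[\partial_ip(Q(y'))-c_o\,\partial_ip(Q(y))\big]\nabla Q_i(y').$$
Take $L^2$ norms and pass to the limit, using (6):
$$\big(\mathbb E\,\Xi[\nabla p(Z)]\big)^{1/2}\le2\eta+\big(\mathbb E|\nabla p(Z')-\sigma\nabla p(Z)|_*^2\big)^{1/2}\le4\eta.$$
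Since $\Xi$ is uniformly bounded on $\ell_*^2$, letting $\eta\to0$ proves the second identity.

### Step 6. A zero–one law

Let $\mathcal H(Z)\subseteq\ell^2_*$ be the closed span of the vectors $\nabla\partial^\beta\phi(Z)$, over all $\beta$. Let $\mathcal E$ be the event that $\partial^\beta\phi(Z)=0$ for all $\beta$, including $\beta=0$. We show that both are almost surely unchanged when the first $q$ coordinates of $Z$ are resampled, giving $\tilde Z$.

Let $\Psi$ be either $\partial^\beta\phi$ or the $\ell^2_*$-valued function $\nabla\partial^\beta\phi$. By (7), its Hermite coefficients satisfy $\sum_\alpha\rho^{-|\alpha|}|\Psi_\alpha|^2<\infty$. This is because $|\alpha|\le\kappa(\alpha)$ and differentiation costs only polynomial factors in $\kappa(\alpha)$.

By Mehler's formula, $\sum_{\alpha\in\mathbb N^q}\rho^{|\alpha|}|h_\alpha(z)|^2$ converges locally uniformly on $\mathbb C^q$. By Cauchy–Schwarz, $\Psi$ is therefore entire in its first $q$ variables for almost every value of the others, and it can be differentiated termwise. Thus almost surely
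$$\Psi(\tilde Z)=\sum_{\alpha\in\mathbb N^q}\frac{(\tilde Z-Z)^\alpha}{\alpha!}\,\partial^\alpha\Psi(Z).$$
The same holds with $Z$ and $\tilde Z$ exchanged, which proves the invariance.

By Kolmogorov's zero–one law, $\Pr(\mathcal E)\in\{0,1\}$. Since $\mathbb E\phi>0$, we have $\Pr(\mathcal E)=0$. Apply the same law to $\operatorname{dist}(h,\mathcal H(Z))$ for $h$ in a countable dense set. It follows that $\mathcal H(Z)$ almost surely equals a deterministic space $\mathcal H$.

By (13), $\Xi$ vanishes on $\mathcal H$ almost surely. By (12), $\langle h,Z\rangle=\langle h,Z'\rangle$ almost surely for each $h\in\mathcal H$. By continuity, this also holds for each $h$ in the $\ell^2$-closure $\overline{\mathcal H}$.

Each $\psi=\partial^\beta\phi$ has its gradient in $\overline{\mathcal H}$ almost surely. Expand $\psi$ in Hermite polynomials for an orthonormal basis adapted to $\overline{\mathcal H}\oplus\overline{\mathcal H}^\perp$. Only the coordinates in $\overline{\mathcal H}$ can appear. Hence $\psi(Z)=\psi(Z')$ almost surely.

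Comparing with (13), every $\partial^\beta\phi(Z)$ vanishes on the event $\{\sigma=-1\}$. So $\Pr(\mathcal E)\ge\varepsilon/2$, a contradiction. ∎

## 5. Proof of Theorem 4

Choose $t_1<t_2<t$ with $\limsup R<C(\mathsf G_{t_1})$, and fix $\varepsilon\in(0,1)$. By Lemma 6(b) and Theorem 5, each coordinate $o$ has a set $A\not\ni o$ with $\operatorname{mmse}(X_o\mid Y^{t_2},X_A)\le\varepsilon$. Its size is at most a constant $M$.

The stabilizer of $o$ is transitive on the other coordinates. So a random image of $A$ under it meets a given set $U$ with probability at most $M|U|/(n-1)$. Greedily, we find at least $(n-1)/M^2$ pairwise disjoint images of $A$. Each satisfies the same mmse bound.

Let $T$ contain each coordinate independently with probability $\varepsilon$. With probability $1-o(1)$, it contains one of these images. So $\operatorname{mmse}(X_o\mid Y^{t_2},T,X_T)\le\varepsilon+o(1)$. Lemma 7 gives $\limsup e(\mathsf G_t)=O(\varepsilon)$, with a constant depending only on $t_2$ and $t$. Let $\varepsilon\to0$. ∎

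## 6. Proof of Theorem 1

At low rate we can afford to reveal only $o(k)$ coordinates, which may be too few to contain an image of $A$. Instead we show that, after $\operatorname{poly}(m)$ random coordinates are revealed, a typical image of $A$ gives almost no further information about the target bit.

### 6.1 Independence on small flats

For a uniformly random affine map $\pi:\mathbb F_2^d\to\mathbb F_2^m$, the Gowers norm of a real function is defined by $\|F\|_{U^d}^{2^d}=\mathbb E_\pi\prod_vF(\pi v)$.

**Inverse theorem (Tao–Ziegler [TZ]).** For all $d\ge2$ and $\eta>0$ there is $\eta'>0$ with the following property. If $F:\mathbb F_2^m\to[-1,1]$ has $\|F\|_{U^d}\ge\eta$, then $|\mathbb E_xF(x)e^{2\pi iP(x)}|\ge\eta'$ for some non-classical polynomial $P$ of degree less than $d$.

Up to an additive constant, each such $P$ equals $\sum_{0<|S|<d}a_S2^{|S|-d}\prod_{i\in S}x_i\bmod1$, with integers $a_S$ and $x_i\in\{0,1\}$ [TZ]. So there are $2^{O(m^{d-1})}$ of them.

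The next lemma is a higher-order version of the pinning lemma of Montanari and Raghavendra–Tan.

**Lemma 9.** Fix $d\ge2$. Let $X:\mathbb F_2^m\to\{\pm1\}$ be random, with arbitrary side information $Y$. There is a random list $T$ of at most $m^{d+1}$ points, independent of $(X,Y)$, with the following property. On average over $\pi$ and $\mathcal F=\sigma(Y,T,X_T)$, the conditional law of $(X_{\pi v})_{v\in\mathbb F_2^d}$ given $\mathcal F$ is within $o(1)$ in total variation of the product of its marginals.

*Proof.* Draw $m$ independent batches, each of $m^d$ independent uniform points. Let $\mathcal F_i$ be generated by $Y$, the first $i$ batches, and the values of $X$ on them. Put $\mu^i=\mathbb E[X\mid\mathcal F_i]$. Martingale increments are orthogonal, so some $i<m$ satisfies
$$\mathbb E\,\mathbb E_x(\mu_x^{i+1}-\mu_x^i)^2\le1/m.\tag{14}$$
Let $T$ consist of the first $i$ batches, so that $\mathcal F=\mathcal F_i$, and write $\mu=\mu^i$.

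Draw $X'$ from the law of $X$ given $\mathcal F$, conditionally independently of $X$ and of the later batches. For each $P$ as above, set $\chi_P=(X'-\mu)e^{2\pi iP}$. Let $E_P$ be the average of $X\chi_P$ over the next batch. Hoeffding's inequality and a union bound give
$$\mathbb E\max_P\big|\mathbb E_xX_x\chi_P(x)-E_P\big|=O(m^{-1/2}).$$
Both $\chi_P$ and $E_P$ are determined by $(\mathcal F_{i+1},X')$, and $\mathbb E[X\mid\mathcal F_{i+1},X']=\mu^{i+1}$. By Jensen's inequality, the same bound holds with $\mu^{i+1}_x$ in place of $X_x$. By (14), it also holds with $\mu_x$.

Subtracting, $F=(X-\mu)(X'-\mu)/4$ satisfies $\mathbb E\max_P|\mathbb E_xF(x)e^{2\pi iP(x)}|=O(m^{-1/2})$. The inverse theorem gives $\mathbb E\|F\|_{U^d}\to0$.

For nonempty $S\subseteq\mathbb F_2^d$, put $K_S(\pi)=\mathbb E[\prod_{v\in S}(X-\mu)_{\pi v}\mid\mathcal F]$. By the Gowers–Cauchy–Schwarz inequality,
$$\mathbb E\,\mathbb E_\pi K_S^2=4^{|S|}\,\mathbb E\,\mathbb E_\pi\prod_{v\in S}F(\pi v)\le4^{|S|}\,\mathbb E\|F\|_{U^d}\to0.$$
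Finally, the indicator of a pattern $(z_v)$ is $\prod_v\frac12\big(1+z_v\mu_{\pi v}+z_v(X-\mu)_{\pi v}\big)$. Expanding this product shows that the total variation distance is $O_d(\sum_{S\neq\emptyset}|K_S|)$. ∎

### 6.2 From bit error to block error

Put $\beta=1-2r/m$. Let $N_\ell$ be the number of codewords of relative weight at most $2^{-\ell}$. For $r\le m/2$, [SS, Theorem 1.1] gives
$$\log N_\ell\le O(m^4)+17(2\ell+6)(r/m)^{\ell-1}k.\tag{15}$$
The following list-decoding step is as in [AS].

**Lemma 10.** There is an absolute constant $K$ with the following property. If $r\to\infty$, $\beta\ge(\log m)^{-2}$ and $C(W)\ge R$, then $P_B(W)\le2^{K/\beta^2}e(W)+o(1)$.

*Proof.* The last term of (15) equals $68(\ell+3)(1-\beta)^{\ell-1}2^{-\ell}k$. This is at most $2^{-\ell-3}k$ for all $\ell\ge\ell_0$, where $\ell_0=O(\beta^{-2})$.

Guess each bit separately. Then output the most likely codeword within relative distance $2^{-\ell_0-1}$ of the guess. By Markov's inequality, $X$ is a candidate except with probability at most $2^{\ell_0+1}e(W)$.

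If $X$ is a candidate, failure requires another codeword within relative distance $2^{-\ell_0}$ of $X$ that is at least as likely. By (1), a codeword at distance $D$ is at least as likely with probability at most $e^{-RD/2}$. The relative minimum distance is $2^{-r}$, so the union bound gives
$$\sum_{\ell=\ell_0}^rN_\ell\,e^{-2^{-\ell-2}k}\le m\exp\big(O(m^4)-2^{-r-3}k\big).$$
Now $2^{-r}k\ge(m/2r)^r$. This is at least $(\sqrt m/2)^r$ if $r\le\sqrt m$, and at least $e^{\beta\sqrt m}$ otherwise. In both cases it is superpolynomial in $m$, so the sum tends to $0$. ∎

### 6.3 Conclusion

It suffices to show that every subsequence has a further subsequence on which $P_B\to0$. Since $R\le1-\delta$, we have $\beta\ge-O(m^{-1/2})$. So we may assume one of three cases.

**Case A: $|\beta|\le(\log m)^{-2}$.** Take $j=\lceil2\log m\rceil$. By (3), eventually $R(m-j,r)\le(1-\delta/2)C(W)$. Theorem 2 gives $P_B\le2^m e^{-\delta^2m^2/8}\to0$.

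**Case B: $\beta>(\log m)^{-2}$ and $\beta\to0$.** Take $j=\lceil\beta^{-1/2}\rceil$. By (3) and Theorem 2,
$$e(W)\le\exp(-\delta^22^{j-3})=o(2^{-K/\beta^2}).$$
Apply Lemma 10.

**Case C: $\beta$ is bounded below by a positive constant.** Then $R\to0$. We may assume that $r$ is bounded or that $r\to\infty$. Fix $\lambda>1$ with $\lambda^5(1-\delta)\le1$.

*Claim.* There is a Gaussian channel or BSC $W_0$ with $C(W_0)\sim\lambda^3R$ and $P_B(W_0)\to0$.

For bounded $r$, this is contained in [ASW, Theorem 1.7]. That theorem states that, for $r=o(m)$ and fixed $\alpha>0$, the block error vanishes on the BSC of capacity $(1+\alpha)R$.

Suppose $r\to\infty$. Put $t_i=(2\ln2)\lambda^iR$, so that $C(\mathsf G_{t_i})\sim\lambda^iR$. By Lemma 6(b), $2e(\mathsf G_{t_1})\le1/\lambda+o(1)$.

Fix $\varepsilon>0$. Theorem 5 gives a set $A\not\ni0$ of bounded size with $\operatorname{mmse}(X_0\mid Y^{t_2},X_A)\le\varepsilon$. It lies in a subspace of some fixed dimension $d\ge2$. By affine invariance, for every injective affine $\pi:\mathbb F_2^d\to\mathbb F_2^m$, the bit $X_{\pi0}$ can be guessed from $Y^{t_2}$ and $(X_{\pi v})_{v\ne0}$ with error at most $\varepsilon$. A random $\pi$ is injective with probability $1-o(1)$.

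Take $T$ from Lemma 9, with $Y=Y^{t_2}$. Under a product law, the other bits do not help to guess $X_{\pi0}$. So, on average over $x$, the bit $X_x$ can be guessed from $(Y^{t_2},T,X_T)$ alone with error at most $\varepsilon+o(1)$. The average mmse is therefore at most $4\varepsilon+o(1)$.

Since $r\to\infty$, we have $|T|\le m^{d+1}=o(nR)$. Lemma 7 now gives
$$(2+o(1))\,e(\mathsf G_{t_3})\,(\lambda^3-\lambda^2)R\le o(R)+(4\varepsilon+o(1))(2\ln2)(\lambda^3-\lambda^2)R.$$
As $\varepsilon$ was arbitrary, $e(\mathsf G_{t_3})\to0$. Lemma 10 proves the claim with $W_0=\mathsf G_{t_3}$.

*Transfer to $W$.* Let $W_1$ be $W$ followed by an erasure with probability $1-1/\lambda$. Then $C(W_1)=C(W)/\lambda\ge\lambda^4R$. By the claim and Fano's inequality, $I(X;Y)=k-o(k)$ on $W_0$. By Lemma 8, the same holds on $W_1$. Lemma 6(a) gives
$$2n\,e(W)\,C(W)(1-1/\lambda)\le o(k).$$
Since $nC(W)\ge k$, we get $e(W)\to0$.

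If $r\to\infty$, Lemma 10 gives $P_B(W)\to0$. If $r$ is bounded, rounding the bitwise guess to the nearest codeword gives $P_B(W)\le2^{r+1}e(W)\to0$. ∎
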